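\documentclass{IEEEtran}
\usepackage{amsmath,amssymb,enumerate,cite}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]

\title{Optimal Partitioned Cyclic Difference Packings with Arbitrary Block Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\boldmath
The least index of a partitioned cyclic difference packing (PCDP) in $\bbZ_n$ is determined for every list of block sizes not exceeding $\kappa$ and every $n\geq\kappa^{C\kappa}$, where $C$ is an absolute constant. The counting bound is attained unless an explicit parity condition fails. In particular, an optimal PCDP in $\bbZ_{km}$ with $m$ base blocks of size $k$ exists for every $k\geq2$ and all $m\geq k^{Ck}$. More generally, frequency-hopping sequences meeting the Lempel--Greenberger bound exist for every length $n>m$ whenever the number $m$ of frequencies is large in terms of $n/m$. It also follows that cyclic $(v,k,1)$ difference families exist for all large $v\equiv1\pmod{k(k-1)}$.
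\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{frequency-hopping} radio changes its carrier according to a periodic sequence over $m$ frequencies. Users who run shifts of one sequence interfere whenever two shifts agree, so the largest out-of-phase Hamming autocorrelation should be small. Lempel and Greenberger \cite{LG} gave a lower bound for it, which equals $\lfloor n/m\rfloor$ for period $n>m$. Grouping time indices by frequency turns a sequence into a partition of $\bbZ_n$. Fuji-Hara {\em et al.} \cite{FMM} used this to restate the problem in terms of what are now called {\em partitioned cyclic difference packings} (PCDPs). The same partitions give the difference systems of sets from which Levenshte{\u\i}n \cite{Lev} built comma-free codes.

Most known optimal PCDPs come from finite fields or from recursion, and require $n$ or $m$ to factor suitably \cite{FMM,GFM,CGY}. For $m$ base blocks of a common size $k$, Chee, Ling, and Yin \cite{CLY} reached the bound when every prime factor of $m$ exceeds $k$. Their main theorem treats $k=3$ for all $m\not\equiv8,16\pmod{24}$. The two remaining classes are covered by recent constructions of Zhang and Cao \cite{ZC}, who also report some examples with $k=4,5$. As far as we know, there was no $k\geq4$ for which all large $m$ had been settled.

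We settle all large $m$ for every $k$. In fact, we find necessary and sufficient conditions for the existence of a PCDP with any prescribed block sizes, provided that $n\geq\kappa^{C\kappa}$, where $\kappa$ bounds the sizes (Theorem \ref{main}). There is no restriction on the factorization of $n$, and the tight cases, in which every difference must occur equally often, are included.

The tight cases contain a classical problem. The existence of cyclic $(v,k,1)$ difference families is settled for $k=3$ \cite{Pel} and $k=4$ \cite{ZFW}, and has remained open for $k\geq5$ (see \cite{LFWZ}). For prime $v\equiv1\pmod{k(k-1)}$, Wilson \cite{Wil} proved asymptotic existence, and Buratti and Pasotti \cite{BP} showed that $v>\binom k2^{2k}$ suffices. For general $v$, packings that miss $o(v)$ differences are known; see Feng {\em et al.} \cite{FHW} and Chee \cite{Chee}. We obtain exact families, with disjoint base blocks, for all $v\equiv1\pmod{k(k-1)}$ with $v\geq k^{Ck}$.

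The proof uses the absorbing method \cite{RRS}, with Montgomery's bipartite template \cite{Mon} and a random reservoir arranged as in Nenadov and Pehova \cite{NP}. M\"uyesser and Pokrovskiy \cite{MP} have applied this method to matching problems in groups. The new ingredient here is a pair of small configurations, built from reflections of $\bbZ_n$, that exchange one point for another, or one difference for another, and change nothing else.

\section{Mathematical Preliminaries}

We follow the notation of \cite{CLY}, and write $[n]=\{1,\ldots,n\}$. Let $\D$ be a partition of $\bbZ_n$ into nonempty {\em base blocks}. For $g\neq0$, let $\Phi_\D(g)$ count the ordered pairs $(x,y)$ that lie in a common block and satisfy $x-y=g$. The {\em index} of $\D$ is $\max_{g\neq0}\Phi_\D(g)$. If the index is $\lambda$ and the block sizes form the multiset $K$, then $\D$ is an $(n,K,\lambda)$-PCDP. Exponents in $K$ denote multiplicities. The least index of a partition into $m$ blocks is $\rho(n,m)$, and a partition attaining it is {\em optimal}. For $n>m$ we have \cite{FMM,CLY}
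\begin{equation}\label{lower}
\rho(n,m)\geq\lfloor n/m\rfloor.
\end{equation}

Let $\lambda\geq1$, and let $K$ be a multiset of positive integers with sum $n$. We call $(n,K,\lambda)$ {\em admissible} if the following hold.
\begin{enumerate}[({A}1)]
\item $\sum_{s\in K}\binom s2\leq\lfloor\lambda(n-1)/2\rfloor$.
\item If $n$ is even, equality holds in (A1), and all members of $K$ are congruent to $k$ modulo $2$, then
\[
\lfloor\lambda n/4\rfloor\equiv(k-1)n/2\pmod2.
\]
\end{enumerate}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\kappa\geq2$, $n\geq\kappa^{C\kappa}$, and $\lambda\geq1$, and let $K$ be a multiset of elements of $[\kappa]$ with sum $n$. Then $\bbZ_n$ has a partition with block sizes $K$ and index at most $\lambda$ if and only if $(n,K,\lambda)$ is admissible.
\end{theorem}

It is convenient to recast the problem as one of exact covering. The elements of $\bbZ_n$ are called {\em points}. To each class $\pm g$ with $g\neq0,n/2$ we attach $\lambda$ {\em slots} $(\pm g,j)$, $j\in[\lambda]$. If $n$ is even, we attach $\lfloor\lambda/2\rfloor$ {\em special} slots to the class $n/2$. References to $n/2$ are to be ignored when $n$ is odd. Points and slots are {\em cells}, and every cell other than a special slot is {\em ordinary}.

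An element of $\bbZ_n$ is {\em even} if it lies in $2\bbZ_n$, and {\em odd} otherwise. A slot has the parity of its class. The {\em type} of a cell records its parity and whether it is a point or a slot. There are four types if $n$ is even, and two if $n$ is odd. For a set $S$ of cells, $S_\tau$ denotes its part of type $\tau$.

A {\em tile} of size $s$ consists of $s$ points and $\binom s2$ distinct slots, one of class $\pm(x-y)$ for each pair $\{x,y\}$ of these points. A {\em blank} is a single slot. A pair with difference $n/2$ is counted twice by $\Phi_\D(n/2)$. Hence a partition with block sizes $K$ and index at most $\lambda$ exists if and only if the set of all cells can be partitioned into blanks and tiles whose sizes form $K$.

\begin{proposition}\label{nec}
If such a partition exists, then $(n,K,\lambda)$ is admissible.
\end{proposition}

\begin{IEEEproof}
There are $\lfloor\lambda(n-1)/2\rfloor$ slots, which gives (A1). A tile of size $s$ with $a$ odd points has
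\begin{equation}\label{parity}
a(s-a)\equiv(s-1)a\pmod2
\end{equation}
odd slots. If $n$ is even, there are $n/2$ odd points and $\lfloor\lambda n/4\rfloor$ odd slots. Under the hypotheses of (A2) there are no blanks, and summing (\ref{parity}) over the tiles gives the congruence.
\end{IEEEproof}

Section \ref{apps} draws consequences from Theorem \ref{main}. Sections \ref{refl} and \ref{rand} supply the constructions, and Section \ref{exist} combines them.

\section{Applications}\label{apps}

\subsection{Frequency-Hopping Sequences and Comma-Free Codes}

\begin{corollary}\label{rho}
Let $n=m\mu+\epsilon>m$ with $0\leq\epsilon<m$, and suppose that $n\geq(\mu+1)^{C(\mu+1)}$. Then an $(n,[(\mu+1)^\epsilon\mu^{m-\epsilon}],\mu)$-PCDP exists, and so $\rho(n,m)=\lfloor n/m\rfloor$.
\end{corollary}

\begin{IEEEproof}
For these block sizes,
\[
\mu(n-1)-\sum_{s\in K}s(s-1)=\mu(m-\epsilon-1)\geq0,
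\]
so (A1) holds with $\lambda=\mu$. If $\epsilon>0$, sizes of both parities occur. If $\epsilon=0$, then $\mu(m-1)\geq2$, so (A1) is strict. In either case (A2) is vacuous. Apply Theorem \ref{main} and (\ref{lower}).
\end{IEEEproof}

When $\epsilon=0$, we may take $\kappa=\mu$ in this argument.

\begin{corollary}
An optimal $(km,[k^m],k)$-PCDP exists for all $k\geq2$ and $m\geq k^{Ck}$.
\end{corollary}

By the correspondence in \cite{FMM}, Corollary \ref{rho} gives a sequence meeting the Lempel--Greenberger bound whenever $n$ is large and $1<n/m\leq c\log n/\log\log n$, for an absolute constant $c>0$. By \cite[Section III-B]{CLY}, each of these PCDPs is also a difference system of sets of minimum redundancy, and so yields a comma-free code that is optimal in that sense.

\subsection{Difference Families}

A cyclic $(v,k,\lambda)$ {\em difference family} is a family of $k$-subsets of $\bbZ_v$ whose differences cover each nonzero element exactly $\lambda$ times. It is {\em disjoint} if its members are pairwise disjoint. Disjoint families are studied in \cite{Bur,FHW}.

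\begin{corollary}
Let $1\leq\lambda\leq k-1$ and $v\geq k^{Ck}$. A disjoint cyclic $(v,k,\lambda)$ difference family exists if and only if
\begin{enumerate}[(i)]
\item $k(k-1)$ divides $\lambda(v-1)$; and
\item $8$ divides $\lambda v$ in the case where $k$ is odd and $v$ is even.
\end{enumerate}
In particular, a cyclic Steiner system $S(2,k,v)$ exists for every $v\geq k^{Ck}$ with $v\equiv1\pmod{k(k-1)}$.
\end{corollary}

\begin{IEEEproof}
Condition (i) is necessary by counting. Assume it, and put $t=\lambda(v-1)/(k(k-1))$, so that $kt<v$. Adding singletons identifies the families in question with the partitions of index at most $\lambda$ that have sizes $K=[k^t1^{v-kt}]$. Equality holds in (A1). Condition (A2) applies only when $k$ is odd and $v$ is even. Then $\lambda$ is even by (i), and (A2) says that $\lambda v/4$ is even. The Steiner system consists of all translates of a family with $\lambda=1$.
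\end{IEEEproof}

\section{Constructions from Reflections}\label{refl}

Until Section \ref{summary}, we assume that $\kappa$ exceeds a sufficiently large absolute constant $\kappa_0$, and that
\begin{equation}\label{standing}
n\geq\kappa^{1280\kappa},\qquad1\leq\lambda\leq\kappa.
\end{equation}
Constants implied by $O(\cdot)$ are absolute. There are at most $\kappa n$ cells, each type has at least $n/5$ ordinary cells, and a tile of size at most $\kappa$ has at most $\kappa^2$ cells. In this section, $k$ is a fixed integer with $2\leq k\leq\kappa$.

A {\em form} is an expression $c+\sum_i\epsilon_iz_i$ in variables $z_i$, where $c\in\bbZ_n$ and the $\epsilon_i\in\{0,\pm1\}$ are not all zero.

\begin{lemma}\label{generic}
Suppose we are given a list of ``point forms'', no two equal, and a list of ``difference forms'', no two equal or opposite, with at most $2\kappa^3$ forms in all. Let $F$ be a set of at most $n/\kappa^4$ cells. Then the variables can be given values, of any prescribed parities, so that
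\begin{enumerate}[(i)]
\item the point forms give distinct points outside $F$; and
\item the difference forms give distinct classes, none of which is $0$, $n/2$, or the class of a slot in $F$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Choose the values independently and uniformly, subject to their parities. Each form takes a forbidden value with probability $O((|F|+1)/n)$. Each equation $\ell=\pm\ell'$ to be avoided either has no solution or has a variable with coefficient $\pm1$ or $\pm2$. It therefore holds with probability at most $4/n$. The total probability of failure is $O(1/\kappa)$.
\end{IEEEproof}

In particular, outside such a set $F$ there is a tile of ordinary cells having any size up to $\kappa$ and any prescribed parities for its points. Using the points $z_1,z_1+n/2,z_3,\ldots,z_k$, we also get a tile of size $k$ that contains a given special slot and otherwise consists of ordinary cells outside $F$.

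A {\em switch} between two cells $u$ and $v$ is a set $A$ of other cells such that each of $A\cup\{u\}$ and $A\cup\{v\}$ can be partitioned into tiles of size $k$.

\begin{lemma}\label{half}
Let $u,c,u'\in\bbZ_n$ satisfy $u+u'=2c$, and let $F$ be a set of at most $n/(2\kappa^4)$ cells. Let $\bar u,\bar c,\bar u'$ be either
\begin{enumerate}[(i)]
\item the points $u,c,u'$, assumed distinct; or
\item ordinary slots of the classes $\pm u,\pm c,\pm u'$, these classes being distinct.
\end{enumerate}
Then there is a switch between $\bar u$ and $\bar u'$ that has at most $2\kappa^3$ cells, contains $\bar c$, and otherwise consists of ordinary cells outside $F$.
\end{lemma}

\begin{IEEEproof}
Add the three cells to $F$. In each case we give two families of $2k$ blocks in terms of variables. We then apply Lemma \ref{generic} to the nonconstant points and differences, and give each nonconstant difference the first slot of its class.

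(i) Take a $k\times k$ array with a variable $z_{ij}$ in every position except $(1,1)$. Let $P_1,\ldots,P_k$ be its rows when $u$ is placed in position $(1,1)$. Let $Q_1,\ldots,Q_k$ be its columns when $c$ is placed there instead. With $\sigma(z)=2c-z$, the two families are
\[
\{P_i,\ \sigma(Q_i):i\in[k]\}\quad\text{and}\quad\{\sigma(P_i),\ Q_i:i\in[k]\}.
\]
Each covers $c$ and all the points $z_{ij}$ and $2c-z_{ij}$. The first also covers $u$, and the second also covers $\sigma(u)=u'$. A reflection preserves the classes of differences, so both families have the same differences. These come from pairs of positions in a common row or column, and different pairs involve different sets of variables. Hence Lemma \ref{generic} applies.

(ii) Delete the diagonal of a $k\times k$ array, and put a variable $z_{ij}$ in every remaining position except $(1,2)$. Let $P_i$ be row $i$ when $u$ is placed in position $(1,2)$. Let $Q_i$ be column $i$ when $c$ is placed there instead. Each of these sets has $k-1$ entries. With further variables $t_1,\ldots,t_k$, the first family is
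\[
t_i+(P_i\cup\{0\}),\quad t_i+(Q_i\cup\{2c\}),\qquad i\in[k],
\]
and the second is
\[
t_i+(P_i\cup\{2c\}),\quad t_i+(Q_i\cup\{0\}),\qquad i\in[k].
\]
Both cover the points of the sets $t_i+(P_i\cup Q_i\cup\{0,2c\})$. Both have the differences within the $P_i$ and within the $Q_i$, together with $z_{ij}$ and $z_{ij}-2c$ for each variable $z_{ij}$. Up to sign, the remaining differences are $u$ and $c$ in the first family, and $2c-u=u'$ and $c$ in the second.

It remains to check the hypotheses of Lemma \ref{generic}. Row $i$ and column $i$ share no position. So point forms with the same linear part differ by two of the constants $0,2c,u$, or by two of $0,2c,c$. Difference forms with the same linear part, up to sign, are among $z_{ij},z_{ij}-2c,z_{ij}-u$ or among $z_{ij},z_{ij}-2c,z_{ij}-c$. In both triples the constants are distinct, because $u,u',c$, and $2c$ are nonzero.
\end{IEEEproof}

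\begin{example}
In case (ii), take $k=3$ and $(u,c,u')=(1,3,5)$. Before translation, one choice of the two families is
\[
\begin{array}{lll}
\{0,1,10\}&\{0,20,22\}&\{0,27,35\}\\
\{6,20,27\}&\{6,3,35\}&\{6,10,22\}
\end{array}
\]
and
\[
\begin{array}{lll}
\{6,1,10\}&\{6,20,22\}&\{6,27,35\}\\
\{0,20,27\}&\{0,3,35\}&\{0,10,22\}.
\end{array}
\]
Each has $18$ distinct differences, and the two lists agree except that $1$ is replaced by $5$. After the three columns are translated by $0$, $40$, and $80$, both families partition the same $18$ points.
\end{example}

\begin{proposition}\label{switch}
Let $F$ be a set of at most $n/\kappa^5$ cells. Between any two distinct ordinary cells of the same type there is a switch consisting of $O(\kappa^3)$ ordinary cells outside $F$.
\end{proposition}

\begin{IEEEproof}
Add the two cells to $F$, and represent them by elements $u\neq v$ of $\bbZ_n$. For two slots of the same class, take $v=-u$. Since the parities agree, $v-u=2y$ for some $y\neq0$. For $c\in\bbZ_n$, put $u'=2c-u$ and $c'=c+y$, so that
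\[
u+u'=2c,\qquad u'+v=2c'.
\]
For all but $O(|F|)$ choices of $c$, the elements $c,c',u'$ give three distinct points outside $F$. Likewise, for all but $O(|F|)$ choices they give three distinct classes of ordinary slots that avoid $F$. Fix such a choice, and add the three corresponding cells $\bar c,\bar c',\bar u'$ to $F$.

Two applications of Lemma \ref{half} give disjoint switches $A_1$ between $\bar u$ and $\bar u'$, and $A_2$ between $\bar u'$ and $\bar v$. Then $A_1\cup A_2\cup\{\bar u'\}$ is the required switch. To cover $\bar u$, let $A_2$ cover $\bar u'$. To cover $\bar v$, let $A_1$ cover $\bar u'$.
\end{IEEEproof}

We link switches together by the following result.

\begin{lemma}[Montgomery {\cite[Lemma 10.7]{Mon}}]\label{template}
For every integer $h$ above an absolute constant $h_0$, there is a bipartite graph of maximum degree at most $40$, with classes $\mathsf X$ and $\mathsf Y\cup\mathsf Z$, where $|\mathsf X|=3h$ and $|\mathsf Y|=|\mathsf Z|=2h$, such that for every $h$-subset $\mathsf Z'$ of $\mathsf Z$ there is a perfect matching between $\mathsf X$ and $\mathsf Y\cup\mathsf Z'$.
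\end{lemma}

\begin{proposition}[Absorber]\label{absorber}
Let $F$ be a set of at most $n/\kappa^{11}$ cells, and let $R\subseteq F$ consist of ordinary cells. For each type $\tau$, let $h_\tau>h_0$ be an integer with $h_\tau\leq|R_\tau|\leq2h_\tau$. Then there is a set $A$ of $O(\kappa^5|R|)$ cells outside $F$ with the following property. Whenever $R'\subseteq R$ satisfies $|R'_\tau|=h_\tau$ for all $\tau$, the set $A\cup R'$ can be partitioned into tiles of size $k$.
\end{proposition}

\begin{IEEEproof}
Call a cell {\em new} if it is ordinary, lies outside $F$, and has not yet been chosen. We treat each type $\tau$ in turn. Take the graph of Lemma \ref{template} with $h=h_\tau$. Identify $R_\tau$ with a subset of $\mathsf Z$, delete the rest of $\mathsf Z$, and identify $\mathsf Y$ with $2h$ new cells of type $\tau$.

Fix parities for $k$ points so that a tile on them has a cell of type $\tau$. For each $x\in\mathsf X$, choose a set $E_x$ of new cells whose types are those of such a tile with one cell of type $\tau$ removed. For each edge $xy$, choose a tile $T_{xy}$ of new cells with these parities, and a type-preserving bijection
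\[
\theta_{xy}:T_{xy}\to E_x\cup\{y\}.
\]
For each $u\in T_{xy}$, choose a switch of new cells between $u$ and $\theta_{xy}(u)$. Let $A$ consist of all the new cells chosen. There are $O(|R|)$ edges, each requiring $O(\kappa^5)$ cells. Thus $|F|+|A|\leq n/\kappa^5$ throughout, and Lemma \ref{generic} and Proposition \ref{switch} permit every choice.

Given $R'$, take for each $\tau$ a perfect matching between $\mathsf X$ and $\mathsf Y\cup R'_\tau$. If $xy$ is outside the matching, let its switches cover $T_{xy}$. If $xy$ is in the matching, use $T_{xy}$ as a tile, and let its switches cover $E_x\cup\{y\}$. Every cell of $A\cup R'$ is covered once.
\end{IEEEproof}

\section{Constructions from Random Samples}\label{rand}

Put
\[
p=\kappa^{-16},\qquad\xi=p^8,\qquad\zeta=\xi^2.
\]
By (\ref{standing}), $n\geq\xi^{-10\kappa}$. We use the inequalities of Azuma and McDiarmid in their standard forms \cite{McD}.

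\subsection{Patterns and Typical Weights}

A {\em pattern} of size $s\in[\kappa]$ is the complete graph on $\{0,1,\ldots,s\}$ with a parity assigned to each vertex, the vertex $0$ being even. A {\em sample} of it consists of elements $x_0,\ldots,x_s\in\bbZ_n$ of these parities and an index $j_e\in[\lambda]$ for each edge $e$. All of these are chosen independently and uniformly. A {\em point edge} $0a$ receives the point $x_a-x_0$. A {\em slot edge} $e=ab$, with $a,b\neq0$, receives the slot $(\pm(x_b-x_a),j_e)$, or nothing if $x_b-x_a\in\{0,n/2\}$. A {\em blank pattern} is defined in the same way with $s=1$, except that its only edge is a slot edge. There are at most $2^{\kappa+2}$ patterns, and each edge has a well-defined type.

Write $X_e$ for what the edge $e$ receives, $X_J$ for the set of cells received by a set $J$ of edges, and $X$ for the set of all cells received. A sample is {\em proper} if all edges receive cells and these are distinct. In that case $X$ is a tile or a blank.

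\begin{lemma}\label{basic}
The following hold for every pattern.
\begin{enumerate}[(i)]
\item $X_e$ takes all ordinary cells of the type of $e$ with equal probability, which is at most $4/n$.
\item $X_e$ and $X_f$ are independent when $e\neq f$.
\item Given that $X_e$ is a specified cell, the sample is improper with probability $O(\kappa^4/n)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Part (i) is immediate, and (ii) holds because some end of $f$ is not on $e$. For (iii), each other edge receives nothing with probability at most $4/n$, by (ii). Distinct edges $ab$ and $cd$ receive the same cell only if they are of the same kind and $x_a-x_b=\pm(x_c-x_d)$. If, after cancellation, this equation involves a variable off $e$, its conditional probability is at most $4/n$. Otherwise the two edges form a triangle with $e$. Then $e$ is a slot edge and the equation says that its difference is zero, which is impossible.
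\end{IEEEproof}

A {\em weight} is a nonnegative function $w$ on cells. For a set $S$ of cells, put $w(S)=\prod_{v\in S}w(v)$. Suppose that for each pattern we have chosen a function $\psi$ on samples, with $0\leq\psi\leq4$, that vanishes on improper samples. A {\em test} is a quantity
\[
Y(w)=\bbE_{x_a}\bigl[\chi\cdot(w(X_J)-1)\bigr].
\]
Here we specify a pattern, a function $\chi\in\{1,\psi\}$, a vertex $a$, a set $J$ of edges at $a$, and the values of all indices and all variables other than $x_a$. There are at most $n^{3\kappa}$ tests. Each has the form
\begin{equation}\label{test}
Y(w)=\sum_S\nu(S)(w(S)-1),
\end{equation}
where $\nu$ is a measure on sets of at most $\kappa$ ordinary cells. Its total mass is at most $4$, and the sets containing a given cell have mass at most $16\kappa/n$. We call $w$ {\em typical} if $|Y(w)|\leq\zeta$ for every test.

\begin{lemma}\label{count}
Let $w$ be typical, let $e\neq f$ be edges of a pattern, and let $v,u$ be ordinary cells of their respective types. Then
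\begin{enumerate}[(i)]
\item $|\bbE[\psi\,w(X)]-\bbE[\psi]|\leq2\kappa\zeta$;
\item $|\bbE[\psi\,(w(X\setminus\{v\})-1)\mid X_e=v]|\leq2\kappa\zeta$;
\item if $M\geq1$ and $w\leq M$ on all cells, then
\[
\bbE[\psi\,w(X\setminus\{v\})\mid X_e=v,\ X_f=u]\leq5M^5.
\]
\end{enumerate}
Part (ii) also holds when $e$ is the only edge.
\end{lemma}

\begin{IEEEproof}
We use the telescoping argument familiar from counting lemmas. Let $I$ be a nonempty set of vertices, and let $J$ be the set of edges not contained in $I$. Fix all indices and the variables on $I$. List the other vertices as $a_1,\ldots,a_d$, where $d\leq\kappa$. Let $J_i$ consist of the edges from $a_i$ to $I\cup\{a_1,\ldots,a_{i-1}\}$, and put $W_i=w(X_{J_i})$.

Averaging over the variables in reverse order, and using the tests with $\chi=1$, gives
\[
\bbE[W_1\cdots W_{i-1}]\leq(1+\zeta)^\kappa\leq2.
\]
Wherever $\psi\neq0$, we have $w(X_J)=W_1\cdots W_d$. Hence
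\[
\bbE[\psi\,(w(X_J)-1)]=\sum_{i=1}^d\bbE[W_1\cdots W_{i-1}\,\psi\,(W_i-1)].
\]
Averaging first over $x_{a_i}$ bounds the $i$th term by $2\zeta$ in absolute value. So the sum is at most $2\kappa\zeta$ in absolute value.

Now take $I=\{0\}$ for (i), $I=e$ for (ii), and $I=e\cup f$ for (iii), and average over the fixed values. In the last case, $I$ contains at most five edges other than $e$, and their weights contribute a factor of at most $M^5$.
\end{IEEEproof}

\subsection{A Reservoir}

\begin{proposition}\label{reservoir}
There is a set $R$ of at most $2p\kappa n$ ordinary cells, with at least $pn/10$ of each type, that has the following property. For every pattern, every edge $e$ of it, every ordinary cell $v$ of the type of $e$, and every set $F$ of at most $p^6n$ cells, some proper sample has $X_e=v$ and all its other cells in $R\setminus F$.
\end{proposition}

\begin{IEEEproof}
Put each ordinary cell in $R$ independently with probability $p$. The size conditions hold with probability at least $3/4$, by Chebyshev's inequality. Let $w$ be $1/p$ on $R$ and zero elsewhere, and let $\psi$ indicate that a sample is proper.

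By (\ref{test}), each test has mean zero. Changing the membership of one cell changes it by at most $16\kappa p^{-\kappa}/n$. By McDiarmid's inequality, it exceeds $\zeta$ in absolute value with probability at most
\[
2\exp\bigl(-\zeta^2p^{2\kappa}n/(128\kappa^3)\bigr)\leq\exp(-\sqrt n).
\]
Since $n^{3\kappa}\exp(-\sqrt n)<1/2$, we can fix $R$ so that the size conditions hold and $w$ is typical.

Lemmas \ref{basic} and \ref{count} now give
\[
\bbE[\psi\,w(X\setminus\{v\})\mid X_e=v]\geq1/2.
\]
Samples with $X_f\in F$ for some $f\neq e$ contribute at most
\[
\kappa^2|F|\cdot(4/n)\cdot5p^{-5}\leq20\kappa^2p<1/2.
\]
Some other sample therefore makes a positive contribution, and it is as required.
\end{IEEEproof}

\subsection{Nearly Complete Packings}

In this subsection, $F$ is a set of at most $n/\kappa^5$ cells, and $U$ is the set of ordinary cells outside $F$. We first correct the irregularity caused by deleting $F$. This step plays the role of regularity boosting in \cite{GKLO}.

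\begin{lemma}\label{uniform}
Every pattern has a function $\psi$, with $0\leq\psi\leq4$ and $\bbE\psi=1$, that is supported on proper samples with $X\subseteq U$ and has the following property. Under the probability measure with density $\psi$, each $X_e$ is uniform on the cells of $U$ of its type.
\end{lemma}

\begin{IEEEproof}
Let $U_e$ be this set of cells. Let $B$ indicate that the sample is improper or meets $F$, and put $\eta=1/(2\kappa^2)$. By Lemma \ref{basic}, for $v\in U_e$,
\[
\bbE[B\mid X_e=v]\leq4\kappa^2|F|/n+O(\kappa^4/n)\leq\eta.
\]
Consider families of functions $\phi_e:U_e\to[0,2\eta]$, extended by zero. Put $\Sigma=\sum_e\phi_e(X_e)$, so that $0\leq\Sigma\leq1$. Define a new family by
\[
\phi'_e(v)=\bbE[B(1+\Sigma)\mid X_e=v],\qquad v\in U_e.
\]
Its values again lie in $[0,2\eta]$. The map $\phi\mapsto\phi'$ contracts distances in the supremum norm by a factor of at most $\kappa^2\eta=1/2$, so it has a fixed point.

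For this fixed point, let $\psi_0=(1-B)(1+\Sigma)$, so that $0\leq\psi_0\leq2$. Pairwise independence gives
\[
\bbE[\psi_0\mid X_e=v]=1+\sum_{f\neq e}\bbE[\phi_f(X_f)],\qquad v\in U_e.
\]
The right side does not depend on $v$. Also, $\bbE\psi_0\geq\bbP(X_e\in U_e)\geq1/2$. By Lemma \ref{basic}(i), we may take $\psi=\psi_0/\bbE\psi_0$.
\end{IEEEproof}

The next result is a sequential form of the semi-random method \cite{Rodl}. Surviving cells are reweighted by their survival probabilities, much as in \cite{FGKMT}. We give the proof because we need the dependence on $\kappa$.

\begin{proposition}\label{greedy}
Suppose that a list of patterns has, in total, at most $(1-2\xi)|U_\tau|$ edges of each type $\tau$. Then the patterns on the list have proper samples whose sets of cells are pairwise disjoint subsets of $U$.
\end{proposition}

\begin{IEEEproof}
The list has at most $\kappa n$ members. Define typicality using the functions of Lemma \ref{uniform}, and let $\psi_t$ be the function for the $t$th member. Start with $w_0=1$. At step $t$, draw a sample with density $\psi_tw_{t-1}(X)/Z_t$, where $Z_t=\bbE[\psi_tw_{t-1}(X)]$. Let $T_t$ be its set of cells, and let $q_t(v)$ be the probability, given the past, that $v\in T_t$. Put
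\[
w_t(v)=\begin{cases}0,&v\in T_t,\\w_{t-1}(v)/(1-q_t(v)),&v\notin T_t.\end{cases}
\]
Stop if $w_t$ is not typical. At every step performed, $Z_t\geq1-2\kappa\zeta$ by Lemma \ref{count}(i), so the step is well defined. The sets $T_t$ are disjoint. It suffices to show that, with positive probability, the process never stops early.

{\em Bounds on the weights.} Cells outside $U$ keep weight one. Let $v\in U_\tau$ have $w_{t-1}(v)>0$, and let the $t$th pattern have $d_t$ edges of type $\tau$. By Lemmas \ref{count}(ii) and \ref{uniform},
\begin{equation}\label{load}
\frac{q_t(v)}{w_{t-1}(v)}\leq\frac{d_t}{Z_t}\left(\frac1{|U_\tau|}+\frac{8\kappa\zeta}n\right)\leq\frac{(1+\xi)d_t}{|U_\tau|}.
\end{equation}
If $v\notin T_t$, the left side equals $1/w_{t-1}(v)-1/w_t(v)$. Summing over the steps shows that a surviving cell satisfies
\[
1/w_t(v)\geq1-(1+\xi)(1-2\xi)\geq\xi.
\]
Thus $w_t\leq1/\xi$ after every step performed. It follows from (\ref{load}), Lemma \ref{basic}, and Lemma \ref{count}(iii) that, for $u\neq v$,
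\begin{equation}\label{small}
q_t(v)\leq\frac{\xi^{-2}}n,\qquad\bbP(u,v\in T_t\mid\text{past})\leq\frac{\xi^{-7}}{n^2}.
\end{equation}

{\em Drift of a test.} For a set $S$ of at most $\kappa$ cells,
\[
\bbE[w_t(S)\mid\text{past}]=w_{t-1}(S)\,\frac{\bbP(S\cap T_t=\emptyset\mid\text{past})}{\prod_{v\in S}(1-q_t(v))}.
\]
By (\ref{small}) and the Bonferroni inequalities, the numerator and denominator are both at least $1-\sum_{v\in S}q_t(v)\geq1/2$, and exceed the first of these bounds by at most $\kappa^2\xi^{-7}/n^2$. Since $w_{t-1}(S)\leq\xi^{-\kappa}$, equation (\ref{test}) gives
\[
\bigl|\bbE[Y(w_t)\mid\text{past}]-Y(w_{t-1})\bigr|\leq\xi^{-2\kappa}/n^2.
\]

{\em Increments of a test.} The sets meeting $T_t$ have $\nu$-mass at most $16\kappa^3/n$, and the weight of each changes by at most $\xi^{-\kappa}$. The weight of any other set $S$ changes by at most
\[
w_t(S)\sum_{v\in S}q_t(v)\leq\kappa\xi^{-\kappa-2}/n.
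\]
Hence $|Y(w_t)-Y(w_{t-1})|\leq\xi^{-2\kappa}/n$.

Freeze the process when it stops. Each test starts at zero, and its total drift is at most $\kappa\xi^{-2\kappa}/n\leq\zeta/2$ in absolute value. Subtracting the drift leaves a martingale with increments at most $2\xi^{-2\kappa}/n$. By Azuma's inequality, the final value of the test exceeds $\zeta$ in absolute value with probability at most
\[
2\exp\bigl(-\zeta^2\xi^{4\kappa}n/(32\kappa)\bigr)\leq\exp(-\sqrt n).
\]
A union bound over the tests completes the proof.
\end{IEEEproof}

\section{The Existence of $(n,K,\lambda)$-PCDPs}\label{exist}

An {\em item} is a request for a blank or for a tile of a specified size. The size determines the numbers of point edges and slot edges in a pattern for the item, but the parities remain to be chosen.

\subsection{Balancing Parities}

\begin{lemma}\label{balance}
Let $n$ be even and $2\leq k\leq\kappa$. Consider at most $\kappa n$ items of size at most $\kappa$ or blank, at least $n/(2\kappa^7)$ of which have size $k$. Suppose they have $P$ point edges and $Q$ slot edges in all. Let $\alpha$ and $\beta$ be integers within $2n/\kappa^9$ of $P/2$ and $Q/2$, respectively. Assume that one of the following holds:
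\begin{enumerate}[(i)]
\item some item is a blank or has size $s\not\equiv k\pmod2$;
\item $\beta\equiv(k-1)\alpha\pmod2$.
\end{enumerate}
Then the items can be given patterns having exactly $\alpha$ odd point edges and $\beta$ odd slot edges in all.
\end{lemma}

\begin{IEEEproof}
Choose all parities independently at random, and put $a_0=\lfloor k/2\rfloor$. For each $a\in\{a_0-1,a_0,a_0+1\}$, an item of size $k$ has exactly $a$ odd point edges with probability at least $1/(3(k+1))$. By Chebyshev's inequality, there is an outcome in which each of these three values occurs for at least $n/(10\kappa^8)$ items of size $k$, and the two totals are within $O(\kappa^3\sqrt n)$ of $P/2$ and $Q/2$.

Let $(x,y)$ be the vector that must be added to the totals to reach $(\alpha,\beta)$. If (i) fails, then (ii) and (\ref{parity}) give $y\equiv(k-1)x\pmod2$. If (i) holds, changing one parity in the item concerned changes $y-(k-1)x$ by an odd number. So we may assume this congruence in either case, with $x,y=O(n/\kappa^9)$.

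Put $\delta=k-2a_0\in\{0,1\}$. The congruence gives integers $i,j=O(n/\kappa^9)$ with
\[
(x,y)=i(1,\delta-1)+j(1,\delta+1).
\]
For an item of size $k$, increasing the number of odd point edges from $a_0$ to $a_0+1$ adds $(1,\delta-1)$ to the totals. Increasing it from $a_0-1$ to $a_0$ adds $(1,\delta+1)$. The reverse changes subtract these vectors. There are enough items to make all $|i|+|j|$ changes.
\end{IEEEproof}

\subsection{Piecing Together}

\begin{proposition}\label{suff}
Assume (\ref{standing}) and $\kappa>\kappa_0$. If $(n,K,\lambda)$ is admissible and every member of $K$ is at most $\kappa$, then the cells can be partitioned into blanks and tiles whose sizes form $K$.
\end{proposition}

\begin{IEEEproof}
If at most $n/\kappa^6$ members of $K$ exceed one, choose the corresponding tiles one at a time by Lemma \ref{generic}. The remaining points become tiles of size one, and the remaining slots become blanks. We may therefore assume that some $k\geq2$ occurs at least $n/\kappa^7$ times in $K$.

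Create an item for each member of $K$, together with
\[
\lfloor\lambda(n-1)/2\rfloor-\sum_{s\in K}\binom s2
\]
blank items. These items request exactly as many points and slots as there are.

{\em Step 1: Setting cells and items aside.} Take $R$ from Proposition \ref{reservoir}. By the remark after Lemma \ref{generic}, we can cover the special slots by disjoint tiles of size $k$ that avoid $R$. Let $F_0$ be their union, so that $|F_0|\leq\kappa^3$.

Put $N=\lfloor p^7n\rfloor$. For each type, designate $N$ items of size $k$ as {\em spare}, and give them a pattern having an edge of that type. Let $r_\tau$ be the total number of edges of type $\tau$ among all spare items. Then
\begin{equation}\label{spare}
\sum_\tau r_\tau\leq4\kappa^2N\leq p^6n.
\end{equation}
Apply Proposition \ref{absorber}, with $h_\tau=|R_\tau|-r_\tau$, to obtain a set $A$ disjoint from $F_0\cup R$. Put $F=F_0\cup R\cup A$, and let $U$ be its complement. We have $|F|=O(\kappa^6pn)$, so $|F|\leq n/\kappa^9$.

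All the sets $A\cup R'$ in Proposition \ref{absorber} have the same number of points, and hence require the same number of tiles. Reserve this many items of size $k$.

{\em Step 2: Choosing patterns.} Consider the items used for $F_0$, the reserved items, and the spare items. They all have size $k$, and together they account for exactly $|F_\tau|$ cells of each type $\tau$. In particular, there are at most $|F|$ of them. The other items, which we call {\em free}, request as many points and slots as $U$ contains. At least $n/(2\kappa^7)$ free items have size $k$.

We claim that the free items can be given patterns with exactly $|U_\tau|$ edges of each type $\tau$. This is automatic if $n$ is odd. If $n$ is even, let $\alpha$ and $\beta$ count the odd points and odd slots of $U$. Each is within $|F|+\kappa$ of half the corresponding total. Suppose that condition (i) of Lemma \ref{balance} fails. Then equality holds in (A1), and all members of $K$ have the parity of $k$. The congruence
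\[
\#\{\text{odd slots}\}\equiv(k-1)\,\#\{\text{odd points}\}\pmod2
\]
holds for the set of all cells by (A2), and for $F$ by (\ref{parity}). It therefore holds for $U$, which is condition (ii). Lemma \ref{balance} proves the claim.

{\em Step 3: Covering most of $U$.} For each pattern, if it is assigned to $M$ free items, postpone $\lceil2\xi M\rceil$ of them. Proposition \ref{greedy} realizes all the other free items disjointly in $U$. Let $L$ be the uncovered part of $U$. The postponed items have exactly $|L_\tau|$ edges of each type $\tau$, and
\[
|L|\leq\kappa^2(2\xi\kappa n+2^{\kappa+2})\leq N.
\]

{\em Step 4: Using the reservoir.} Assign to each $v\in L$ its own spare item having an edge of the type of $v$. Realize these items in turn by Proposition \ref{reservoir}, each containing its cell $v$ and otherwise using unused cells of $R$. Then realize all remaining spare and postponed items inside $R$, applying the same proposition with $v$ an unused cell of $R$ of a suitable type.

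The number of cells of $R_\tau$ needed in this step is exactly
\[
r_\tau+|L_\tau|-|L_\tau|=r_\tau.
\]
By (\ref{spare}), at most $p^6n$ cells of $R$ have been used at any time, so every application is valid.

{\em Step 5: Absorption.} The unused part $R'$ of $R$ has exactly $h_\tau$ cells of each type $\tau$. The only uncovered cells are those of $A\cup R'$. Proposition \ref{absorber} partitions them into tiles of size $k$, and these realize the reserved items.
\end{IEEEproof}

\subsection{Summary}\label{summary}

\begin{IEEEproof}[Proof of Theorem \ref{main}]
Necessity is Proposition \ref{nec}. For sufficiency, replace $\kappa$ by $\max\{\kappa,\kappa_0+1\}$. If $C$ is large enough, then $n\geq\kappa^{1280\kappa}$ holds after this replacement. If $\lambda>\kappa$, we may also replace $\lambda$ by $\kappa$. Indeed,
\[
\sum_{s\in K}\binom s2\leq\frac{(\kappa-1)n}2<\left\lfloor\frac{\kappa(n-1)}2\right\rfloor,
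\]
so $(n,K,\kappa)$ is admissible. Proposition \ref{suff} now gives the required partition.
\end{IEEEproof}

\section{Concluding Remarks}

For bounded block sizes and large $n$, counting and parity are the only obstructions to the existence of a PCDP. The parity obstruction does not arise for nearly equal block sizes, so the bound $\rho(n,m)\geq\lfloor n/m\rfloor$ is attained throughout the range of Corollary \ref{rho}.

Some lower bound on $n$ in terms of $\kappa$ is needed. For example, $\rho(n,2)>n/2$ when $n\equiv2\pmod4$ and $n>2$ \cite{CLY}. Also, a partition of index one with $n=k^2-k+1$, one block of size $k$, and all other blocks singletons would give a projective plane of order $k-1$. The Bruck--Ryser theorem \cite{BR} excludes this for infinitely many $k$.

We have not determined the true threshold. Our bound $\kappa^{C\kappa}$ has the same form as that of \cite{BP} for difference families of prime order, and it leaves small $m$ open for $k\geq4$. It would be interesting to know whether a polynomial in $\kappa$ suffices.

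\end{document}
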